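# Margulis asymptotics without curvature assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the prime geodesic theorem and Margulis's volume asymptotics for every closed manifold without conjugate points whose fundamental group is Gromov hyperbolic or, more generally, contains a contracting element. No divergence property, residual finiteness, entropy gap or expansivity is assumed. The same asymptotics hold for every Riemannian metric on a closed surface of negative Euler characteristic, with conjugate points allowed. Both results come from a counting theorem for cocompact actions on arbitrary proper geodesic spaces.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension at least $2$, with universal cover $X$, deck group $\Gamma$ and volume entropy $h$. If $M$ has no conjugate points, then $h$ is the topological entropy of the geodesic flow [FM]. Let $P(T)$ be the number of free homotopy classes of oriented loops that contain a loop of length at most $T$.

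We say that $M$ satisfies the *Margulis asymptotics* if, as $T\to\infty$,
$$P(T)\sim\frac{e^{hT}}{hT},\qquad \#\{\gamma\in\Gamma: d(p,\gamma q)\le T\}\sim c(p,q)e^{hT},\qquad \operatorname{vol}B(p,T)\sim c(p)e^{hT}$$
for all $p,q\in X$, with positive continuous functions $c$.

### Previous results

Margulis [Mar] proved these formulas in negative curvature. Ricks [Ri] and Link [Li] extended them to rank one spaces of nonpositive curvature.

For manifolds without conjugate points, Climenhaga, Knieper and War [CKW1] proved uniqueness and mixing of the measure of maximal entropy under four hypotheses:

- (H1) $M$ also carries a metric of negative curvature;
- (H2) geodesic rays in $X$ with a common origin diverge;
- (H3) $\Gamma$ is residually finite;
- (H4) the entropies of non-expansive measures are bounded away from $h$.

They proposed this as a starting point for the Margulis asymptotics, and in [CKW2] they deduced the formula for $P(T)$ under the same hypotheses. These hold for surfaces of genus at least $2$; see also [PW]. In higher dimensions, (H2) is a question going back to Green in the 1950s [BM], and (H4) is not known in general.

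The best later results known to me remain conditional. Knieper [Kn] weakens (H1) to Gromov hyperbolicity, but keeps (H2), (H3) and a hypothesis on the expansive set. Wu [Wu] assumes visibility, continuous Green bundles and a hyperbolic closed geodesic.

For general metrics, only bounds up to multiplicative constants were known [Co, CK, Ya, GY]. Exact asymptotics required additional fine structure, such as the CAT(0) inequality [Ri] or strong hyperbolicity [Ca].

### New results

An isometry $g$ is *contracting* if $n\mapsto g^no$ is a quasi-isometric embedding and balls disjoint from the orbit $\langle g\rangle o$ have nearest-point projections to it of uniformly bounded diameter.

**Theorem A.** *Let $M$ be a closed manifold without conjugate points, of any dimension at least $2$. If $\pi_1(M)$ is Gromov hyperbolic or, more generally, contains a contracting isometry of $X$, then $M$ satisfies the Margulis asymptotics.*

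This removes (H2), (H3) and (H4), and weakens (H1). Contracting elements exist in rank one nonpositive curvature [BF]. They also exist, for every metric, when $\Gamma$ is hyperbolic relative to proper subgroups: make the maximal elementary subgroup of a loxodromic element peripheral [Os] and apply [DS, Si]. Some hypothesis of this kind is necessary, since the formulas fail for the product of a hyperbolic surface and a circle.

**Theorem B.** *Every smooth Riemannian metric on a closed surface of negative Euler characteristic satisfies the Margulis asymptotics.*

For an isometry $\gamma$, put
$$\ell(\gamma)=\lim_{n\to\infty}\frac{d(o,\gamma^no)}n,\qquad L(\gamma)=\inf_{z}d(z,\gamma z).$$
Then $\ell\le L$, and $P(T)$ counts the conjugacy classes with $L\le T$. The difference $L-\ell$ is bounded when the space is Gromov hyperbolic or CAT(0).

**Theorem C.** *Let a torsion-free non-cyclic group $\Gamma$ act properly and cocompactly by isometries on a proper geodesic space, with a contracting element and growth exponent $h$. Suppose that $L-\ell$ is bounded. Then exactly one of the following holds.*

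1. *The number of conjugacy classes with $\ell\le T$ is asymptotic to $e^{hT}/(hT)$.*
2. *There are $a>0$ and $h'<h$ such that all but $O(e^{h'T})$ of these classes have $\ell\in a\mathbb Z$.*

*The first alternative holds whenever two contracting elements have incommensurable stable lengths.*

The proofs do not use the measure of maximal entropy, and they do not settle its uniqueness in dimension at least $3$.

### Method

Using the exact projections of Bestvina, Bromberg, Fujiwara and Sisto, we identify all but an exponentially small proportion of conjugacy classes with cyclic words in a free semigroup (§2). Distances become min-plus products of kernels. A compactness argument produces a word $w$ such that $\ell$ is additive up to $\varepsilon$ on words beginning with $w$ (§3).

The errors accumulate along a long word, so renewal theorems such as [La] do not apply directly. Instead we count by an argument that cuts a word only a bounded number of times (§§4–5). It is modelled on Kesten's ratio limit theorem for self-avoiding walks [Ke].

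Two conditions then remain to be checked. Without conjugate points, both follow from Poincaré recurrence of Busemann functions (§6). On surfaces, they follow from planarity (§7).

**Conventions.** In §§2, 3 and 5, $\Gamma$ acts on $X$ as in Theorem C, except that $L-\ell$ need not be bounded. Geodesics are minimizing. Fix $o\in X$ and put $\|\gamma\|=d(o,\gamma o)$. The *exponent* of $E\subset\Gamma$ is
$$\limsup_{T\to\infty}\frac1T\log\#\{\gamma\in E:\|\gamma\|\le T\}.$$
The exponent $h$ of $\Gamma$ is finite. A set is *small* if its exponent is less than $h$. The symbol $\pm c$ stands for a quantity in $[-c,c]$.

## 2. A free semigroup that sees almost every conjugacy class

### Projections

We use standard facts about contracting elements; see [ACT, Ya]. The maximal elementary subgroup containing a contracting element is virtually cyclic, hence cyclic here. Write it as $H=\langle g\rangle$. Then $g$ is contracting.

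The letters $Y,Z$ denote left cosets of $H$. For $s,t\in Y$, write $t-s=j$ if $t=sg^j$. This orders each coset. We identify $H$ with $\mathbb Z$.

For $z\in X$, let $\pi_Y(z)$ be the least $t\in Y$ minimizing $d(z,to)$, and put $\delta_Y(z,z')=\pi_Y(z')-\pi_Y(z)$. The bounded geodesic image property and the Morse property give a constant $C$ with the following properties.

- **(G1)** $|\delta_Y(z,z')|\le Cd(z,z')+C$.
- **(G2)** If $z_1,z_2,z_3$ lie in this order on a geodesic, then $\pi_Y(z_2)$ is within $C$ of the interval with endpoints $\pi_Y(z_1)$ and $\pi_Y(z_3)$.
- **(G3)** If $|\delta_Y(z,z')|\ge C$, then every geodesic from $z$ to $z'$ passes within $C$ of $to$, for each $t\in Y$ between $\pi_Y(z)$ and $\pi_Y(z')$.

The projections of the cosets to one another satisfy the axioms of [BBF]; see [ACT]. By [BBFS, Theorem 4.1 and Lemma 4.13], they can be modified equivariantly, by a bounded amount, so that the Behrstock inequality becomes an equality of sets.

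Take the least element of each modified projection. This gives equivariant elements $\pi_Y(Z)\in Y$, defined for $Z\ne Y$. Put $\delta_Y(Z,Z')=\pi_Y(Z')-\pi_Y(Z)$. There is a constant $\theta$ with the following properties.

- **(P1)** $|\pi_Y(Z)-\pi_Y(z)|\le\theta$ for all $z\in Zo$.
- **(P2)** If $|\delta_Y(Z,Z')|>\theta$, then $\pi_Z(Y)=\pi_Z(Z')$ and $\pi_{Z'}(Y)=\pi_{Z'}(Z)$.
- **(P3)** Given $Z,Z'$, only finitely many $Y$ satisfy $|\delta_Y(Z,Z')|>\theta$.

Fix $R>C$ larger than the diameter of $X/\Gamma$. Put $\kappa=\theta+CR+C$, and fix an even integer $K\ge10\kappa$. Let $B$ be the closed ball of radius $R$ about $g^{K/2}o$. Then
$$|\pi_Y(z)-\pi_Y(\gamma H)|\le\kappa\qquad\text{if } z\in\gamma B\text{ and }\gamma H\neq Y.\tag{2.1}$$

### Unique factorization

For $\gamma\notin H$, define integers
$$\operatorname{out}(\gamma)=\pi_H(\gamma H),\qquad\operatorname{in}(\gamma)=\pi_H(\gamma^{-1}H).$$
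They satisfy $\operatorname{out}(g^i\gamma g^j)=\operatorname{out}(\gamma)+i$ and $\operatorname{in}(g^i\gamma g^j)=\operatorname{in}(\gamma)-j$. Also, $\operatorname{in}(\gamma)=0$ if and only if $\pi_{\gamma H}(H)=\gamma$. Set
$$\mathcal L=\{\operatorname{in}=0\},\qquad\mathcal R=\{\operatorname{out}\ge K\},\qquad S=\mathcal L\cap\mathcal R.$$
A *cut* of $\gamma\notin H$ is a coset $Y\notin\{H,\gamma H\}$ with $\delta_Y(H,\gamma H)\ge K$.

**Lemma 2.1.**

(a) *If $\alpha\in\mathcal L$ and $\beta\in\mathcal R$, then $\alpha\beta\notin H$ and $\alpha H$ is a cut of $\alpha\beta$. Moreover, $\operatorname{out}(\alpha\beta)=\operatorname{out}(\alpha)$ and $\operatorname{in}(\alpha\beta)=\operatorname{in}(\beta)$.*

(b) *Every cut $Y$ of $\gamma$ comes from exactly one such factorization $\gamma=\alpha\beta$, namely the one with $\alpha=\pi_Y(H)$.*

(c) *If $\gamma=\alpha\beta=\alpha'\beta'$ are two distinct such factorizations, then $\alpha\in\alpha'S$ or $\alpha'\in\alpha S$.*

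*Proof.* For $\alpha,\beta\notin H$, equivariance gives
$$\delta_{\alpha H}(H,\alpha\beta H)=\operatorname{out}(\beta)-\operatorname{in}(\alpha).$$
This and (P2) prove (a). The same identity proves (b), because $\pi_Y(H)$ is the only element of $Y\cap\mathcal L$.

For (c), put $Y=\alpha H$, $Y'=\alpha'H$ and $Z=\gamma H$. Then $\delta_Y(H,Y')+\delta_Y(Y',Z)\ge K>2\theta$.

Suppose $\delta_Y(Y',Z)>\theta$. Then $\pi_{Y'}(Y)=\pi_{Y'}(Z)$, so $Y'$ is a cut of $\alpha$. Hence $\alpha=\alpha'x$ with $x\in\mathcal R$ and $\operatorname{in}(x)=\operatorname{in}(\alpha)=0$.

Otherwise $\delta_Y(H,Y')>\theta$. Then $\pi_{Y'}(Y)=\pi_{Y'}(H)$, so $\delta_{Y'}(Y,Z)\ge K$. The first case now applies with $Y$ and $Y'$ exchanged. ∎

In particular, $S$ is a nonempty semigroup not containing $1$. Let $\mathcal L_0$, $\mathcal R_0$ and $A$ be the sets of elements without cuts in $\mathcal L$, $\mathcal R$ and $S$.

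By (P3), an element $\gamma$ has finitely many cuts, and by (c) they are linearly ordered. Factor $\gamma$ at a nonempty set of its cuts. By the lemma, the factors have no cuts precisely when all cuts of $\gamma$ have been used. Thus every element with a cut has a unique expression
$$\gamma=\alpha\,a_1\cdots a_n\,\beta,\qquad \alpha\in\mathcal L_0,\quad a_i\in A,\quad\beta\in\mathcal R_0,\quad n\ge0.\tag{2.2}$$
If $\gamma\in S$, then $\alpha,\beta\in A$. So **$S$ is the free semigroup $A^+$ on $A$.**

Write $A^*$ for $A^+$ together with the empty word. The alphabet is infinite, since $gA\subset A$. In particular, $h>0$.

**Lemma 2.2.** *Two words in $S$ are conjugate in $\Gamma$ if and only if they are cyclic rotations of each other.*

*Proof.* Rotations are conjugate. Conversely, let $y=t^{-1}xt$ with $x,y\in S$. The cosets $Y_j=x^jtH=ty^jH$ are distinct. By Lemma 2.1(a), for $i<j<k$,
$$\pi_{Y_j}(Y_i)=x^jt,\qquad\delta_{Y_j}(Y_i,Y_k)=\operatorname{out}(y)\ge K.$$

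By (P3), $|\delta_{Y_j}(Y_0,H)|\le\theta$ when $|j|$ is large. For large positive $j$ we therefore have $\delta_{Y_j}(H,Y_{j+1})>\theta$, and (P2) gives
$$\pi_{Y_{j+1}}(H)=\pi_{Y_{j+1}}(Y_j)=\pi_{Y_{j+1}}(Y_0).$$
The same argument works for negative indices. So for large $n$, the cosets $H$ and $Y_0$ have the same projection to $Y_n$, and also to $Y_{-n}$.

Translating the second statement by $x^{2n}$ gives $\pi_{Y_n}(x^{2n}H)=\pi_{Y_n}(Y_{2n})$. Hence $Y_n$ is a cut of $x^{2n}$, with factorization $(x^nt)(t^{-1}x^n)$. Therefore $y^{2n}=(t^{-1}x^n)(x^nt)$ is a rotation of $x^{2n}$, and so $y$ is a rotation of $x$. ∎

### The exceptions are small

We use Yang's growth gap theorem [Ya, Theorem C] in the following form. There is $r>0$ such that, for every $f\in\Gamma$, the following set is small: the elements $\gamma$ for which some geodesic $[o,\gamma o]$ does not pass within $r$ of both $to$ and $tfo$ for any $t\in\Gamma$.

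**Lemma 2.3.** *The elements without cuts form a small set, and $S$ has exponent $h$. For some $h'<h$, only $O(e^{h'T})$ conjugacy classes with $L\le T$ are disjoint from $S$.*

*Proof.* **Step 1.** We show that for every $N$ the set
$$V_N=\{\gamma:\delta_Y(o,\gamma o)\le N\text{ for all }Y\}$$
is small.

Fix $s\notin H$ and put $f=g^jsg^{-j}$. By (P1), both $\delta_H(o,fo)$ and $\delta_H(o,f^{-1}o)$ equal $j+O(1)$. Suppose $[o,\gamma o]$ passes within $r$ of $to$ and $tfo$, in either order. By (G1) and (G2), $\delta_Y(o,\gamma o)\ge j-O(1)$ for $Y=tH$ or $Y=tfH$. For $j$ large, this excludes $\gamma\in V_N$, so Yang's theorem applies.

**Step 2.** Write $\gamma\notin H$ as
$$\gamma=g^i\gamma^\circ g^j,\qquad\operatorname{in}(\gamma^\circ)=\operatorname{out}(\gamma^\circ)=0.\tag{2.3}$$
Here $g^i=\pi_H(\gamma H)$ and $g^i\gamma^\circ=\pi_{\gamma H}(H)$. By (P1) and (G3), the points $g^io$ and $g^i\gamma^\circ o$ are at bounded distance from $[o,\gamma o]$. Hence $\|\gamma^\circ\|\le\|\gamma\|+O(1)$ and $|i|,|j|=O(\|\gamma\|+1)$. Passing from $\gamma$ to $\gamma^\circ$ therefore cannot decrease the exponent of a set.

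Since $g^K\gamma^\circ\in S$, the exponent of $S$ is $h$. If $\gamma$ has no cut, neither does $\gamma^\circ$, and (P1) gives $\gamma^\circ\in V_{K+2\theta}$. So the elements without cuts form a small set.

**Step 3.** Only $O(T)$ classes with $L\le T$ meet $H$. In any other class, choose $\gamma$ and $q$ with $d(o,q)\le R$ and $d(q,\gamma q)=L(\gamma)$. Then $\|\gamma\|\le L(\gamma)+2R$. It suffices to show, for a large fixed $N$, that if $\gamma\notin V_N$ then $\gamma$ is conjugate into $S$.

Choose $Y$ with $\delta_Y(q,\gamma q)\ge N-O(1)$. By (G3) and (G1), some $z\in[q,\gamma q]$ within $C$ of $Yo$ satisfies
$$\delta_Y(q,z)\ge N/2-O(1),\qquad\delta_Y(z,\gamma q)\ge N/2-O(1).$$
The path from $\gamma^{-1}z$ through $q$ to $z$ has length $L(\gamma)$, so it is a geodesic. The same holds for the path from $z$ through $\gamma q$ to $\gamma z$. By (G2), $\delta_Y(\gamma^{-1}z,\gamma z)\ge N-O(1)$.

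Since $\gamma Y\ne Y$, (G1) and (P1) give $\delta_Y(\gamma^{-1}Y,\gamma Y)\ge N-O(1)\ge K$. With $t=\pi_Y(\gamma^{-1}Y)$, we get $t^{-1}\gamma t\in S$. ∎

## 3. Kernels and almost additivity

A *kernel* is a continuous function $B\times B\to\mathbb R$. Define
$$(k*k')(p,q)=\min_{r\in B}\big(k(p,r)+k'(r,q)\big),\qquad\lambda(k)=\lim_{n\to\infty}\frac1n\min k^{*n}.$$
The limit exists by superadditivity. The product is associative. Both operations are monotone and commute with adding constants, so they are $1$-Lipschitz in each argument for the uniform norm. Moreover,
$$\lambda(k*k')=\lambda(k'*k),\qquad\lambda(k^{*n})=n\lambda(k),\qquad\min k\le\lambda(k)\le\max k.$$

For $\gamma\in\Gamma$, put $k_\gamma(p,q)=d(p,\gamma q)$.

**Lemma 3.1.** *Let $\alpha\in\mathcal L\cup\{g^K\}$ and $\beta\in\mathcal R$. Every geodesic from $\alpha^{-1}B$ to $\beta B$ meets the interior of $B$. Consequently, $k_{\alpha\beta}=k_\alpha*k_\beta$.*

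*Proof.* By (2.1) and (G1), $\pi_H\le\kappa$ on $\alpha^{-1}B$ and $\pi_H\ge K-\kappa$ on $\beta B$. Apply (G3) with $t=g^{K/2}$. ∎

It follows that $\|\alpha\beta\|=\|\alpha\|+\|\beta\|+O(1)$, and that $\lambda(k_x)=\ell(x)$ for $x\in S$. Each $k_x$ has oscillation at most $4R$. Hence, for $x,y\in S$,
$$k_x=\ell(x)\pm4R,\qquad\ell(xy)=\ell(x)+\ell(y)\pm8R,\qquad\ell(x)=\|x\|+O(1).\tag{3.1}$$

**Proposition 3.2.** *For every $\varepsilon>0$ there is $w\in S$ such that $\ell(xy)=\ell(x)+\ell(y)\pm\varepsilon$ for all $x,y\in wS$.*

*Proof.* Let $\mathcal K$ be the uniform closure of $\{k_x+c:x\in S,\ c\in\mathbb R\}$. By Arzelà–Ascoli, $\mathcal K/\mathbb R$ is a compact topological semigroup. Such a semigroup contains an idempotent $\bar e$ for which $G=\bar e(\mathcal K/\mathbb R)\bar e$ is a compact topological group; any idempotent in the minimal ideal will do [Nu]. Choose a representative $e\in\mathcal K$ with $e*e=e$.

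We claim that $\lambda$ is additive on $e*\mathcal K*e$. For $k$ in this set, let
$$\Phi(k)=\int_G\big(\lambda(k*j)-\lambda(j)\big)\,dj,$$
using Haar probability measure. The integrand depends only on the class of $j$ modulo constants. Invariance of Haar measure gives $\Phi(k*k')=\Phi(k)+\Phi(k')$. By (3.1), $|\Phi-\lambda|\le8R$. Applying this to $k^{*n}$ and dividing by $n$ gives $\Phi=\lambda$, which proves the claim.

Using $e*e=e$ and the cyclic invariance of $\lambda$, we obtain
$$\lambda(e*k*e*k')=\lambda(e*k)+\lambda(e*k')\qquad(k,k'\in\mathcal K).$$
Now choose $w$ so that $k_w$ is within $\varepsilon/4$ of $e$ plus a constant. ∎

## 4. Counting words

This section is independent of the geometry. Let $A$ be any countable alphabet, and let $|x|$ be the number of letters of a word $x$. Let $\ell:A^*\to[0,\infty)$ vanish on the empty word and satisfy the following conditions, for some $D>0$ and $0<h<\infty$.

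- **(W1)** $\ell(xy)=\ell(yx)$, $\ \ell(x^n)=n\ell(x)$, and $\ell(xy)=\ell(x)+\ell(y)\pm D$.
- **(W2)** $N(T)=\#\{x\in A^*:\ell(x)\le T\}$ is finite, $A^*$ has exponent $h$, and $A$ is small.

Exponents here are measured with $\ell$. Put
$$m=\sum_{a\in A}\ell(a)e^{-h\ell(a)}<\infty.$$
For nonempty words $x,y$, let $f_y(x)$ be the proportion of the $|x|$ rotations of $x$ that begin with $y$.

The sums $Z_n(s)=\sum_{|x|=n}e^{-s\ell(x)}$ are finite for $s$ near $h$, and $Z_{n+k}=Z_nZ_ke^{\pm sD}$. Hence $Z_n(s)=e^{nQ(s)\pm sD}$, where $Q$ is convex and therefore continuous near $h$. The series $\sum_nZ_n(s)$ converges for $s>h$ and diverges for $s<h$. So $Q(h)=0$ and $Z_n(h)=e^{\pm hD}$.

Give the words with $n$ letters the probabilities $\mathbb P_n(x)=e^{-h\ell(x)}/Z_n(h)$. Fix a block of $|y|$ consecutive positions. By (W1),
$$\mathbb P_n(\text{the block spells }y\mid\text{all other letters})=e^{-h\ell(y)\pm3hD}.\tag{4.1}$$
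By averaging, this also holds with less conditioning, or with none.

**Lemma 4.1.** *Fix $y\in A^+$. Outside a small set of words $x=a_1\cdots a_n$,*
$$f_y(x)=e^{-h\ell(y)\pm4hD},\qquad\frac1n\sum_i\ell(a_i)=m\,e^{\pm4hD}.$$
*In particular, the words that avoid $y$ form a small set.*

*Proof.* A set $E$ with $\mathbb P_n(E)=O(e^{-cn})$ for some $c>0$ is small. Indeed, by Cauchy–Schwarz,
$$\sum_{x\in E,\ |x|=n}e^{-(h-\sigma)\ell(x)}\le\big(Z_n(h)\mathbb P_n(E)\big)^{1/2}Z_n(h-2\sigma)^{1/2},$$
and this is summable in $n$ for small $\sigma>0$, by continuity of $Q$.

We use Chernoff's bound in its conditional form. Suppose that nonnegative random variables have, given their predecessors, means in a fixed compact interval and a uniformly bounded exponential moment. Then their average lies outside a given neighbourhood of that interval with exponentially small probability.

By (4.1) and the smallness of $A$, this applies to the variables $\ell(a_i)$. It also applies to the indicators that $y$ starts at position $i$, when $i\le n-|y|+1$ runs through one residue class modulo $|y|$. The last $|y|-1$ rotations change $f_y$ by $O(1/n)$. This proves both estimates. Finally, a word avoiding $y$ has $f_y(x)\le|y|/n$. ∎

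Let $\Pi(T)$ be the number of cyclic words with $\ell\le T$.

**Proposition 4.2.** *Suppose that $D=\varepsilon\le1/2$ is sufficiently small in terms of $h$, that $\ell\ge1$ on $A$, and that the differences $\ell(y')-\ell(y)$, for $y,y'\in A^+$, are dense in $\mathbb R$. Then, for all large $T$,*
$$N(T)=(1+O(\varepsilon))\frac{e^{hT}}{hm},\qquad\Pi(T)=(1+O(\varepsilon))\frac{e^{hT}}{hT}.$$
*The constants in $O(\varepsilon)$ depend only on $h$.*

*Proof.* **Step 1: first passage.** Appending a letter increases $\ell$ by at least $1/2$. So every word with more than $2T$ letters has exactly one prefix $xa$, with $a\in A$, such that $\ell(x)\le T<\ell(xa)$. By (4.1),
$$\sum_{\ell(x)\le T<\ell(xa)}e^{-h\ell(xa)}=e^{\pm3h\varepsilon}.\tag{4.2}$$
Similarly, no word with $\ell\in(T-\frac12,T]$ is a proper prefix of another, so the sum of $e^{-h\ell}$ over these words is at most $e^{3h\varepsilon}$. Hence $u(T)=e^{-hT}N(T)$ is bounded.

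**Step 2: approximate translation invariance.** Let $N_y(T)$ count the words that begin with $y$ and have $\ell\le T$. Removing the prefix gives
$$N(T-\ell(y)-\varepsilon)\le N_y(T)\le N(T-\ell(y)+\varepsilon).$$
On the other hand, rotation preserves $\ell$, so Lemma 4.1 gives
$$N_y(T)=\sum_{0<\ell(x)\le T}f_y(x)=e^{-h\ell(y)\pm4h\varepsilon}N(T)+o(e^{hT}).$$
For fixed $y,y'$, it follows that
$$u(T-\ell(y)-\varepsilon)\le e^{5h\varepsilon}u(T)+o(1)\le e^{10h\varepsilon}u(T-\ell(y')+\varepsilon)+o(1).$$
Thus $u(T+t)\le e^{10h\varepsilon}u(T)+o(1)$ for a dense set of $t$. Since $N$ is monotone, this holds for every real $t$ with $11$ in place of $10$. Using both $t$ and $-t$, we obtain
$$u(T+t)=e^{\pm11h\varepsilon}u(T)+o(1)\qquad\text{for each fixed }t\in\mathbb R.\tag{4.3}$$

**Step 3: the constant.** Partial summation gives
$$U(T,r):=\sum_{T-r<\ell(x)\le T}e^{-h\ell(x)}=u(T)-u(T-r)+h\int_{T-r}^Tu(t)\,dt.$$
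For $r\ge1/2$, this is $O(r)$ uniformly in $T$. For each fixed such $r$, (4.3) and bounded convergence give
$$U(T,r)=(1+O(\varepsilon))\,hr\,u(T)+o(1).$$

The terms of (4.2) with a given last letter $a$ have sum between
$$e^{-h\ell(a)-h\varepsilon}U(T,\ell(a)-\varepsilon)\quad\text{and}\quad e^{-h\ell(a)+h\varepsilon}U(T,\ell(a)+\varepsilon).$$
Sum over $a$, using $m<\infty$ and dominated convergence. The result is
$$(1+O(\varepsilon))\,hm\,u(T)+o(1)=e^{\pm3h\varepsilon},$$
which is the first assertion.

**Step 4: cyclic words.** There are $O(Te^{hT/2})$ proper powers with $\ell\le T$. Every other nonempty word $x$ has $|x|$ distinct rotations. Hence
$$\Pi(T)=\sum_{0<\ell(x)\le T}\frac1{|x|}+O(Te^{hT/2}).$$
By Lemma 4.1 and (W1), outside a small set,
$$\frac{\ell(x)}{|x|}=me^{\pm4h\varepsilon}\pm\varepsilon=m(1+O(\varepsilon)),$$
because $m\ge Z_1(h)\ge e^{-h\varepsilon}$. The words with $\ell(x)\le(1-\varepsilon)T$ are also negligible. Therefore
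$$\Pi(T)=(1+O(\varepsilon))\frac mT N(T)+o(e^{hT}/T),$$
which gives the second assertion. ∎

## 5. The general counting theorems

We return to $S=A^+\subset\Gamma$. By (3.1) and Lemma 2.3, conditions (W1) and (W2) hold with $D=8R$.

Put $S_w=wA^*$. A word containing $w$ is conjugate into $S_w$. So Lemmas 2.3 and 4.1 give, for each $w\in S$, some $h'<h$ such that
$$\#\{\text{classes with }L\le T\text{ disjoint from }S_w\}=O(e^{h'T}).\tag{5.1}$$

A word is *unbordered* if no nonempty proper prefix is also a suffix. Distinct occurrences of such a word cannot overlap.

**Lemma 5.1.** *Given $w_1\in S$ and $\varepsilon>0$, there is an unbordered $w\in S$ containing $w_1$ with the following properties.*

- *$S_w$ is free on the alphabet $A_w=\{wx:x\in A^*\text{ avoids }w\}$.*
- *Over this alphabet, (W1) and (W2) hold with $D=\varepsilon$ and the same $h$, and $\ell\ge1$ on $S_w$.*
- *Cyclic words over $A_w$ correspond bijectively to the conjugacy classes meeting $S_w$.*

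*Proof.* Take $w_0$ from Proposition 3.2 and a letter $b$ different from its first letter. Put $w=w_0w_1b^j$ with $j\ge|w_0w_1|$. If $w$ had a period $i<|w|$, its first letter would recur at positions $1+i,1+2i,\dots$, one of which lies in the final block $b^j$. So $w$ is unbordered. For large $j$, (3.1) gives $\ell\ge1$ on $S_w$.

Cutting before each occurrence of $w$ proves freeness. Condition (W1) follows from the choice of $w_0$. By (3.1), $S_w$ has exponent $h$, and by Lemma 4.1, $A_w$ is small.

By Lemma 2.2, conjugate words in $S_w$ are rotations of each other over $A$. The rotation starts at an occurrence of $w$, so it is a rotation over $A_w$. ∎

Call $S$ *arithmetic* if $\ell(S_{w_1})\subset a\mathbb Z$ for some $w_1\in S$ and $a>0$.

**Lemma 5.2.**

(a) *If $S$ is arithmetic, then $\ell$ is exactly additive on some $S_w$.*

(b) *Otherwise, $\ell(S_w)-\ell(S_w)$ is dense in $\mathbb R$ for every $w$ given by Lemma 5.1.*

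*Proof.* For (a), apply Lemma 5.1 with $\varepsilon<a$. Every word in $S_w$ is conjugate into $S_{w_1}$. So the additivity error lies in $a\mathbb Z\cap[-\varepsilon,\varepsilon]=\{0\}$.

For (b), let $x,y\in S_w$. The differences $i\ell(x)-j\ell(y)$, with $i,j\ge1$, are dense in the closed subgroup generated by $\ell(x)$ and $\ell(y)$. Suppose the difference set misses an open interval of length $\eta$. Then each of these subgroups is $c\mathbb Z$ with $c\ge\eta$. Fix $x$ and put $n=\lceil\ell(x)/\eta\rceil$. We get $\ell(S_w)\subset(\ell(x)/n!)\mathbb Z$, so $S$ is arithmetic. ∎

**Proof of Theorem C.** If $S$ is arithmetic, (5.1) gives alternative 2. Otherwise, apply Proposition 4.2 to the alphabet $A_w$ of Lemma 5.1, use (5.1), and let $\varepsilon\to0$. This gives alternative 1. The alternatives are incompatible, as one sees by comparing $T=na$ with $T=(n+\frac12)a$.

For the last assertion, we first show that $\ell(S_w)\subset a\mathbb Z$ implies $\ell(g)\in a\mathbb Q$. Put $k_n=k_{g^{nK}w}$. By Lemma 3.1, $k_{n+1}=k_{g^K}*k_n$. By compactness, there are $n_0$, $j\ge1$ and a constant $c$ such that
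$$k_{n+j}=k_n+c\pm a/4$$
for $n=n_0$. The recursion extends this to all $n\ge n_0$.

The numbers $l_n=\ell(wg^{nK}w)=\lambda(k_w*k_n)$ lie in $a\mathbb Z$. So $l_{n+j}-l_n$ is a fixed element of $a\mathbb Z$ for $n\ge n_0$. Since $l_n/n\to K\ell(g)$ by (3.1), we get $jK\ell(g)\in a\mathbb Z$.

Now suppose that alternative 1 fails. The semigroups built from any two contracting elements are then arithmetic, say with constants $a$ and $a'$. All but $O(e^{h'T})$ of the classes with $\ell\le T$ have $\ell\in a\mathbb Z\cap a'\mathbb Z$. By Lemma 5.1 with $\varepsilon=1/2$, the classes with $1\le\ell\le T$ grow with exponent $h$, since a word over $A_w$ with $\ell\le T$ has at most $2T$ rotations. Hence $a/a'$ is rational, and the two stable lengths are commensurable. ∎

Call a kernel *split* if it has the form $\varphi(p)+\psi(q)$. Say that $S$ has *memory loss* if, for every $\varepsilon>0$, some $k_x$ with $x\in S$ is within $\varepsilon$ of a split kernel. This is an approximate version of a notion from the theory of max-plus matrix products [Mai].

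A product with a split factor is split. So if $k_x$ is within $\varepsilon$ of a split kernel, the same is true for every word containing $x$.

**Theorem 5.3.** *Suppose that $S$ is not arithmetic and has memory loss. Then the number of conjugacy classes with $L\le T$ is asymptotic to $e^{hT}/(hT)$. Moreover,*
$$\#\{\gamma:d(p,\gamma q)\le T\}\sim c(p,q)e^{hT}$$
*for a positive continuous function $c$ on $X\times X$.*

*Proof.* Choose $w$ as in Lemma 5.1, with $k_w$ within $\varepsilon$ of a split kernel $\sigma$. For any kernel $k$, and also with the factor $k$ omitted, direct computation gives
$$\lambda(\sigma*k)=\min_p(\sigma*k)(p,p),\qquad\sigma*k*\sigma=\sigma+\lambda(\sigma*k).$$
It follows that, for $z\in S_w$,
$$\ell(z)\le L(z)\le\ell(z)+2\varepsilon,\qquad k_{zw}=k_w+\ell(z)\pm4\varepsilon.\tag{5.2}$$
The first assertion follows from this, (5.1) and Proposition 4.2, by letting $\varepsilon\to0$.

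For the second assertion, we may assume $p,q\in B$. By (2.2) and Lemmas 2.3 and 4.1, every $\gamma$ outside a small set is uniquely of the form
$$\gamma=\alpha\,x_1\,z\,w\,x_2\,\beta.$$
Here $\alpha\in\mathcal L_0$, $\beta\in\mathcal R_0$, the words $x_1,x_2\in A^*$ avoid $w$, and $z\in A_w^*$. All such choices occur.

Let $F$ be the set of these elements with $z$ empty. The factors $\alpha,x_1,x_2,\beta$ range over small sets, and their norms add up to a bounded error. So $F$ is small.

If $\gamma_0\in F$ is obtained from $\gamma$ by deleting $z$, then (5.2) gives $k_\gamma=k_{\gamma_0}+\ell(z)\pm4\varepsilon$. Let $N$ be the counting function of $A_w^*$. Up to $o(e^{hT})$, the orbit count lies between
$$\sum_{\gamma_0\in F}N\big(T-d(p,\gamma_0q)-4\varepsilon\big)\quad\text{and}\quad\sum_{\gamma_0\in F}N\big(T-d(p,\gamma_0q)+4\varepsilon\big).$$
Divide by $e^{hT}$. By Proposition 4.2 and dominated convergence, the lower and upper limits are both
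$$\frac{1+O(\varepsilon)}{hm}\sum_{\gamma_0\in F}e^{-hd(p,\gamma_0q)}\in(0,\infty).$$
These two limits do not depend on $\varepsilon$, and their ratio is $1+O(\varepsilon)$. So they are equal.

Finally, the triangle inequality shows that $\log c$ is $h$-Lipschitz in each variable. ∎

On a closed manifold, $\operatorname{vol}B(p,T)$ is the integral of the orbit count over $q$ in a bounded fundamental domain. The volume asymptotic therefore follows by dominated convergence. For Theorems A and B, it remains to prove that $S$ is not arithmetic and has memory loss.

## 6. Manifolds without conjugate points

Let $M$ be as in Theorem A. It is closed and aspherical of dimension at least $2$, so $\Gamma$ is torsion-free and non-cyclic. Every Riemannian geodesic in $X$ is minimizing.

Write $c_u$ for the geodesic with initial unit vector $u$, and $\phi^t$ for the geodesic flow. Let $V(p,z)$ be the unit vector at $p$ pointing to $z$. Riccati comparison [Eb] bounds the Hessian of $d(\cdot,z)$ at distance at least $1$ from $z$. So there is $\Lambda$ such that
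$$\|\nabla_pV(p,z)\|\le\Lambda\qquad\text{whenever }d(p,z)\ge1.\tag{6.1}$$

### Recurrence of Busemann functions

Let $b_u(z)=\lim_{t\to\infty}\big(d(z,c_u(t))-t\big)$. Call $u$ *recurrent* if there are $t_n\to\infty$ and $\gamma_n\in\Gamma$ such that
$$u_n:=\gamma_n^{-1}\phi^{t_n}u\to u,\qquad b_{u_n}\to b_u\quad\text{locally uniformly}.$$

Liouville-almost every $u$ is recurrent. Indeed, $u\mapsto(u,b_u)$ is a Borel map into a separable metric space. By Poincaré recurrence on $T^1M$, almost every vector in a Borel set $E\subset T^1X$ returns to $\Gamma E$ at arbitrarily large times. Apply this to the preimages of a countable base. No continuity of $u\mapsto b_u$ is needed.

For unit vectors $u,v$ at the same point, put $\chi(u,v)=2-d(c_u(-1),c_v(1))$. This function is continuous and nonnegative, and it vanishes only when $u=v$.

If $u$ is recurrent and based at $p$, then $\gamma_n^{-1}p=c_{u_n}(-t_n)$. Cutting the corner at $p$ gives
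$$d(\gamma_n^{-1}p,z)\le t_n+d(p,z)-\chi(u,V(p,z))+o(1),\tag{6.2}$$
uniformly over all $z$ with $d(p,z)\ge1$.

Fix $w\in S$ and a nonempty open set $O\subset\operatorname{int}B$. Let $U(w,O)$ consist of the unit vectors based in $\operatorname{int}B$ whose geodesics meet $w^{-2}O$ at a negative time and $\operatorname{int}(w^3B)$ at a positive time. This set is open, and it is nonempty by Lemma 3.1.

**Lemma 6.1.** *If $u\in U(w,O)$ is recurrent, then $\gamma_n\in wS$ for large $n$, and $\ell(\gamma_n)=t_n+o(1)$.*

*Proof.* Put $Y_j=w^jH$, and measure positions in $Y_j$ from $w^j$. By Lemma 2.1(a), $Y_i$ projects to position $0$ in $Y_j$ if $i<j$, and to position $\operatorname{out}(w)\ge K$ if $i>j$. Let $n$ be large.

We claim that $\gamma_nH\ne Y_1$ and $\pi_{Y_1}(\gamma_nH)=\pi_{Y_1}(Y_2)$. This is clear if $\gamma_nH=Y_2$. Otherwise, note that $c_u$ meets $B$, $w^3B$ and $\gamma_nB$ in this order. By (2.1) and (G2), $\gamma_nH$ projects to a position at least $K-3\kappa$ in $Y_2$. So $\delta_{Y_2}(Y_1,\gamma_nH)>\theta$, and (P2) proves the claim.

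Similarly, $\gamma_n\notin H$ and $\pi_H(\gamma_n^{-1}H)=\pi_H(Y_{-1})$. This is clear if $\gamma_n^{-1}H=Y_{-1}$. Otherwise, $c_{u_n}$ meets $\gamma_n^{-1}B$, $w^{-2}B$ and $B$ in this order. So $\gamma_n^{-1}H$ projects to a position at most $3\kappa$ in $Y_{-1}$, and (P2) applies again.

Thus $\operatorname{in}(\gamma_n)=0$, and $Y_1$ is a cut of $\gamma_n$. By Lemma 2.1, $\gamma_n\in wS$.

Let $p$ be the base point of $u$. Then $\ell(\gamma_n)\le d(p,\gamma_np)=t_n+o(1)$. For the reverse inequality, note that $b_u(\gamma_nq')=b_{u_n}(q')-t_n$. Hence, uniformly for $q,q'\in B$,
$$k_{\gamma_n}(q,q')\ge b_u(q)-b_u(\gamma_nq')=t_n+b_u(q)-b_u(q')+o(1).$$
The kernel $b_u(q)-b_u(q')$ has $\lambda=0$, so $\ell(\gamma_n)\ge t_n-o(1)$. ∎

### Non-arithmeticity

Fix any $w\in S$. By Fubini's theorem, $U(w,\operatorname{int}B)$ contains two distinct recurrent vectors $u,u'$ with the same base point $p$. Let $(\gamma_n,t_n)$ and $(\gamma_n',t_n')$ be their returns.

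Apply (6.2) to $z=c_{u'}(t_n')$, which is at distance $o(1)$ from $\gamma_n'p$. With Lemma 6.1, this gives
$$\ell(\gamma_n\gamma_n')\le d(\gamma_n^{-1}p,\gamma_n'p)\le\ell(\gamma_n)+\ell(\gamma_n')-\chi(u,u')+o(1).$$
So $\ell$ is not additive on $S_w$. By Lemma 5.2(a), $S$ is not arithmetic.

### Memory loss

For $p\in B$ and $x\in S$ with $d(B,xB)\ge2$, let $\angle_p(x)$ be the diameter of $\{V(p,z):z\in xB\}$. By Lemma 3.1, geodesics from $p$ to $xyB$ pass through $xB$. So extending $x$ on the right does not increase $\angle_p(x)$.

**Lemma 6.2.** *Given $w$ and $O$ as above and $\eta>0$, there are $p'\in O$ and $x\in wS$ with $\angle_{p'}(x)\le\eta$.*

*Proof.* Take a recurrent $u\in U(w,O)$, based at $p$, with $c_u(-\tau)\in w^{-2}O$ for some $\tau>0$. Along a subsequence, $k_{\gamma_n}-t_n$ converges uniformly to a kernel $k$ with $k(p,p)=0$.

Consider the functions $F_j(q)=k^{*j}(p,q)$. They satisfy $F_{j+1}\le k(p,p)+F_j=F_j$. By (3.1) and Lemma 6.1, they are at least $-4R$. They are also $1$-Lipschitz, so they converge uniformly.

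Given $\eta'>0$, fix $j$ with $F_{j+1}\ge F_j-\eta'$. Then, uniformly for $q\in B$,
$$d(\gamma_n^{-1}p,\gamma_n^jq)\ge t_n+d(p,\gamma_n^jq)-\eta'-o(1).$$
Comparison with (6.2) gives $\chi(u,V(p,z))\le2\eta'$ for all $z\in\gamma_n^jB$, once $n$ is large. Thus all the vectors $v=V(p,z)$ can be made as close to $u$ as we wish.

Since every geodesic is minimizing, $V(c_v(-\tau),z)=\dot c_v(-\tau)$. The point $c_v(-\tau)$ is close to $c_u(-\tau)$. By (6.1), all the vectors $V(c_u(-\tau),z)$ are therefore close to $\dot c_u(-\tau)$. Take $p'=w^2c_u(-\tau)$ and $x=w^2\gamma_n^j$. ∎

Given a small $\eta>0$, choose finitely many nonempty open sets $O_i\subset\operatorname{int}B$ such that any choice of one point from each is $\eta$-dense in $B$. Start with a word so long that all its extensions $x$ satisfy $d(B,xB)\ge2$. Apply Lemma 6.2 to each $O_i$ in turn. We obtain one word $x$ with $\angle_p(x)\le\eta$ on an $\eta$-dense subset of $B$.

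By (6.1), $\angle_p(x)\le(1+2\Lambda)\eta$ for every $p\in B$. So for $z,z'\in xB$, the gradient of $d(\cdot,z)-d(\cdot,z')$ is $O(\eta)$ on $B$. Integrating along radii from the centre $p_0$ gives
$$k_x(p,q)=k_x(p,p_0)+k_x(p_0,q)-k_x(p_0,p_0)+O(\eta).$$
Hence $S$ has memory loss. Theorem 5.3 now proves **Theorem A**. ∎

## 7. Arbitrary metrics on surfaces

Let $M$ be a closed surface of negative Euler characteristic. Comparison with a hyperbolic metric shows that $X$ is Gromov hyperbolic and that $X\cup\partial X$ is a closed disc. The group $\Gamma$ is torsion-free. Each nontrivial element $x$ is contracting, with attracting and repelling fixed points $x^+,x^-$ on the circle $\partial X$. Non-commuting elements have no common fixed point.

By Morse's theorem [Mo], applied to the orientable cover if necessary, each nontrivial orientation-preserving $x$ translates some minimizing geodesic line by $\ell(x)$.

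### Non-arithmeticity

Fix $w\in S$. For distinct letters $a,b$, the elements $x=(wa)^2$ and $y=(wb)^2$ of $S_w$ preserve orientation and do not commute.

Replace $y$ by $x^jyx^j$ with $j$ large. Then $y^+$ is close to $x^+$ and $y^-$ is close to $x^-$. So the pair $\{x^+,y^+\}$ does not link $\{x^-,y^-\}$.

Exactly one of the three pairings of four points on a circle is linked. Thus either $\{x^+,x^-\}$ links $\{y^+,y^-\}$, or $\{x^+,y^-\}$ links $\{y^+,x^-\}$. In the second case, replace $x,y$ by $x^ny^n,\ y^nx^n$ with $n$ large; their fixed pairs approach those two pairs.

In either case, we have $x,y\in S_w$ whose minimizing axes cross at a point $p$. A path with a corner is not minimizing, so
$$\ell(xy)\le d(x^{-1}p,yp)<\ell(x)+\ell(y).$$
By Lemma 5.2(a), $S$ is not arithmetic.

### Memory loss

The following planarity argument is familiar from first-passage percolation [LN]. For related results on minimal rays in surfaces, see [Sc].

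Call $(p,\xi)\in X\times\partial X$ *ambiguous* if two distinct minimizing rays from $p$ converge to $\xi$. Distinct minimizing rays from $p$ never meet again. So two rays to $\xi$ bound a region whose closure meets $\partial X$ only at $\xi$. This region determines an open arc of directions at $p$, and every minimizing ray starting in that arc converges to $\xi$.

The arcs for different $\xi$ are therefore disjoint. Hence each $p$ belongs to only countably many ambiguous pairs.

The set of ambiguous pairs is $\sigma$-compact. By Fubini's theorem, we can choose $\xi$, fixed by no nontrivial element of $\Gamma$, such that $(p,\xi)$ is ambiguous only for a null set of $p$.

We claim that $d(\cdot,z)-d(o,z)$ converges locally uniformly as $z\to\xi$. Any subsequential limit $b$ is $1$-Lipschitz and vanishes at $o$. For each $p$, it decreases at unit speed along some minimizing ray from $p$ to $\xi$. This determines $\nabla b$ almost everywhere, so it determines $b$. The claim follows, and it also holds at every translate of $\xi$.

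Choose $\gamma_n$ with $\gamma_no\to\xi$, and write $\gamma_n=g^{i_n}\gamma_n^\circ g^{j_n}$ as in (2.3). The points $g^{i_n}o$ and $g^{i_n}\gamma_n^\circ o$ are at bounded distance from $[o,\gamma_no]$.

Since $\xi\neq g^+,g^-$, the sequence $i_n$ is bounded, and we may assume that it is a constant $i$. No coset of $H$ contains infinitely many $\gamma_n$, since $\xi$ is not fixed by a conjugate of $g$. Hence $g^i\gamma_n^\circ o$ leaves every compact set, and so it converges to $\xi$.

The elements $x_n=g^K\gamma_n^\circ$ lie in $S$, and the sets $x_nB$ converge to $g^{K-i}\xi$. By the claim,
$$k_{x_n}(p,q)-d(o,x_nq)$$
converges uniformly on $B\times B$ to a function of $p$ alone. So $S$ has memory loss. Theorem 5.3 now proves **Theorem B**. ∎
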